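# Beating 1/2 against the online optimum in every matroid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elements of a matroid arrive in a known order with independent values from known distributions, and an independent set must be selected online. The matroid prophet inequality gives an efficient policy that earns 1/2 of the value of the optimal online policy. We give a polynomial-time policy that earns a 1/2 + δ fraction for every matroid and every order, where δ > 0 is an absolute constant.

## 1. Introduction

In *matroid Bayesian online selection* we are given a matroid M on E = {1,…,n} by an independence oracle. We are also given the distributions of independent values v₁,…,vₙ ≥ 0, as explicit finite lists of rationals. At time t a policy sees v_t and irrevocably accepts or rejects t, keeping the accepted set independent. Let OPT be the largest expected total value of an online policy with unlimited computation. A polynomial-time approximation of OPT is called a *philosopher inequality*.

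**Previous results.** Kleinberg and Weinberg [10] obtain 1/2 of the offline optimum, and hence 1/2 of OPT. More recent algorithms [1, 9, 11] reach the same factor, which is optimal against the offline benchmark.

Against OPT, approximation schemes are known for laminar matroids of constant depth [4] and for laminar matroids with left-to-right arrivals [7]. DeHaan and Pashkovich [7], following a question of Gupta, ask how well an efficient policy can approximate OPT. They show that some constant factor below 1 is PSPACE-hard, already for graphic matroids.

The factor 1/2 has been beaten in other Bayesian selection problems. These include bipartite matching (0.51 in [12], later 0.678 in [6]), capacitated allocation [5] and submodular welfare [17]. To my knowledge, 1/2 remained the best factor for general matroids, and even for graphic matroids.

**Theorem.** There is an absolute constant δ > 0 and a randomized polynomial-time online algorithm with expected value at least (1/2 + δ)·OPT on every instance of matroid Bayesian online selection.

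This settles whether 1/2 can be beaten. The δ obtained is extremely small, and the best constant remains open.

**Method and credit.** Our accounting resembles the method that Sumita et al. [15], following Alaei et al. [2], use for task assignment with reusable agents. They sample proposals from a fractional solution and charge each proposal the *future profit of the agent it occupies*. These charges cost the fractional solution at most what the policy earns, which gives 1/2.

A matroid has no agents. Parallel classes are the natural substitute, but they do not suffice: Alon et al. [3] give hard instances of arbitrarily large girth. We let the agents be the parallel classes that appear *after a cheap contraction* W. An element e is charged c_e(W), the profit of later elements in its class. We then prove two statements.

1. If the 1/2 analysis is nearly tight, the optimal online policy pays almost no charge, for every cheap W (Lemma 6).
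2. Every fractional solution x has a random cheap W and a rounding that beats 1/2 unless x has little value or pays a large charge (Proposition 7).

No-regret learning then finds a good x.

Three ideas are borrowed. The prices in Section 2 are the one-matroid case of the surplus fixed point of MacRury, Nuti and Vondrák [11], who build on [9]. Section 3 is a matroid analogue of the free–deterministic decomposition of Sun, Tang and Wang [16]. Lemma 8 uses Singla's reversibly updated sample [14]; see also [1].

**Conventions.** Delete loops and elements whose value is identically 0. Write r and cl for rank and closure, r(Z | Y) = r(Y∪Z) − r(Y), and u(Z) = Σ_{a∈Z} u_a for a vector u. A *coloop* of a set is a member not spanned by the other members. Algorithms may toss coins with rational biases.

Let τ be a sufficiently small absolute constant with 1/τ an integer, and put

γ = τ, σ = τ², L = τ⁻⁴, κ = τ¹⁴, ε = τ³².

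Constants in O(·) are independent of τ and of the instance. We prove the theorem with δ = ε/8.

## 2. Prices and the factor 1/2

Given prices p_t, let μ_t = 𝔼(v_t − p_t)⁺ be the *surplus* of t. Put Φ = μ(E) and U_θ = {t : p_t ≥ θ}.

**Lemma 1.** In polynomial time one can compute positive prices such that:

- (a) Φ = ∫₀^∞ r(U_θ) dθ.
- (b) μ(Z) ≤ θ·r(Z | U_θ) whenever Z ⊆ E∖U_θ. In particular μ_t ≤ p_t.
- (c) A polynomial-time policy Π₀ earns at least Φ.

*Proof.* We build flats ∅ = E₀ ⊂ E₁ ⊂ … ending at E. Given E_{i−1}, consider the submodular function

f_θ(Z) = r(Z | E_{i−1}) − θ⁻¹ Σ_{t∈Z} 𝔼(v_t − θ)⁺, for Z ⊆ E∖E_{i−1}.

For nonempty Z it has a unique root θ(Z) > 0. Let θ_i = max_Z θ(Z), so that min f_{θ_i} = 0. Let D_i be the maximal minimizer of f_{θ_i}. Give its elements price θ_i, and put E_i = E_{i−1} ∪ D_i. Maximality implies that E_i is a flat and that θ_{i+1} < θ_i.

To compute θ_i, start with Z = E∖E_{i−1}. While min f_{θ(Z)} < 0, replace Z by the minimal minimizer of f_{θ(Z)}. Then θ(Z) increases. Minimal minimizers shrink as θ grows, so O(n) submodular minimizations suffice.

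By construction,

μ(Z) ≤ θ_i·r(Z | E_{i−1}) for Z ⊆ D_i, with equality for Z = D_i.  (1)

Summing the equalities gives (a). For (b), bound μ(Z∩D_i) by θ·r(Z∩D_i | U_θ ∪ (Z∩E_{i−1})) and telescope.

The policy Π₀ greedily accepts elements with v_t ≥ p_t in the matroid ⊕_i (M/E_{i−1})|D_i. Its output A is independent in M. Let K be the set of elements that are spanned in this direct sum by previously accepted elements when they arrive. The event t ∈ K is independent of v_t, so Π₀ earns 𝔼p(A) + Φ − 𝔼μ(K). By (1), μ(K) ≤ p(A). ∎

By (a), every independent set has total price at most Φ. Let Q be the set chosen by an optimal deterministic online policy, and put d(θ) = r(U_θ) − |Q∩U_θ| ≥ 0. Since p(Q) = Φ − ∫d,

2Φ − OPT = 𝔼∫₀^∞ d(θ)dθ + 𝔼 Σ_{t∉Q} (v_t − p_t)⁺ + 𝔼 Σ_{t∈Q} (p_t − v_t)⁺.  (2)

So OPT ≤ 2Φ, and Π₀ already beats 1/2 unless

OPT ≥ (2 − ε)Φ.  (★)

Under (★), each of the three terms on the right of (2) is at most εΦ.

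**Rounding the prices.** A *grid* is a set {λ(1+κ)^j : j ∈ ℤ} with λ > 0. Given a grid, let P_t be p_t rounded down to it. For a grid point g, define

- g⁺ = (1+κ)g;
- the *layer* N_g = {t : P_t = g};
- the matroid M_g = (M/U_{g⁺})|N_g, with rank function r_g.

Let M° = ⊕_g M_g, with closure cl°. If Z is independent in M°, then it is independent in M. Moreover Z∖U_g is independent in M/U_g for each grid point g.

Let R(Z) = Σ_g g·r_g(Z∩N_g), which is the P-weight of any M°-basis of Z. Let null(Z) = P(Z) − R(Z). Lemma 1 gives

R(Z) ≤ Φ and μ(Z) ≤ (1+κ)R(Z).  (3)

**Lemma 2.** Under (★), one of the at most n grids that contain a price satisfies

𝔼 null(Q) ≤ Σ_g g·𝔼d(g) ≤ 2εΦ/κ.

Call such a grid *good*.

*Proof.* Since Q is independent, |Q∩U_g| ≤ r(U_{g⁺}) + r_g(Q∩N_g). Hence |Q∩N_g| − r_g(Q∩N_g) ≤ d(g⁺). This gives the first inequality for every grid.

Take λ = (1+κ)^u with u uniform in [0,1]. The average of Σ_g g·𝔼d(g) is 𝔼∫d / ln(1+κ) ≤ εΦ/ln(1+κ). Choose a grid that is no worse than average, and scale it up until it first contains a price. No set U_g changes, and the sum grows by a factor of at most 1+κ. ∎

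## 3. Reduction to rare high values

Call the value v_t *high* if v_t ≥ 2Lp_t. Put h_t = 𝔼[v_t·1{v_t is high}] and H = h(E).

Let Π₁ be the policy that accepts elements of T = {t : v_t ≥ (1+κ)p_t} greedily in M°.

**Lemma 3.** Assume (★) and fix a good grid. Then either Π₁ earns at least (1+κ)Φ, or H ≥ (1 − 2τ⁴)Φ.

*Proof.* By (2),

𝔼 Σ_{t∉T} (v_t − p_t)⁺ ≤ εΦ + κ𝔼p(Q) ≤ 2κΦ.  (4)

Also 𝔼P(T∖Q) ≤ εΦ/κ, again by (2). Since null(T) ≤ null(Q) + P(T∖Q), we get 𝔼 null(T) ≤ 3εΦ/κ.

Put z_t = Pr[t∈T] and

ν_t = 𝔼[(v_t − p_t)·1{t∈T and v_t is not high}] ≤ 4L·P_t z_t.

If ν(E) < τ⁴Φ, then (4) gives H ≥ (1 − 2τ⁴)Φ. So assume ν(E) ≥ τ⁴Φ.

Let K = {t : t ∈ cl°(T_{<t})}, where the subscript restricts a set to earlier arrivals. The event t ∈ K is independent of v_t. Thus

𝔼ν(K) ≤ 4L·𝔼P(T∩K) = 4L·𝔼 null(T) ≤ 12κΦ.

Define ψ(Z) = (1+κ)R(Z) − (μ−ν)(Z). Since K ⊆ cl°T and μ ≥ ν, the value of Π₁ is at least

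𝔼R(T) + Φ − 2κΦ − 𝔼μ(K) ≥ Φ − 15κΦ + 𝔼ψ(cl°T).  (5)

The function ψ is submodular, and ψ ≥ ν ≥ 0 by (3). It is therefore subadditive. Also ψ(cl°Z) ≤ ψ(Z).

Take m = τ⁻⁹ independent copies of T, and let C be the M°-closure of their union. The properties above give

m·𝔼ψ(cl°T) ≥ 𝔼ψ(C) ≥ 𝔼ν(C).

Now run greedy in M° on the m copies in succession. In each copy, t is accepted with probability at least z_t·Pr[t∉C]. The total accepted P-weight is at most Φ. Hence Σ_t P_t z_t Pr[t∉C] ≤ Φ/m, and

𝔼ν(C) ≥ ν(E) − 4LΦ/m ≥ (τ⁴ − 4τ⁵)Φ.

So (5) is at least (1 + τ¹³ − 19τ¹⁴)Φ ≥ (1+κ)Φ. ∎

## 4. Opportunity costs

Fix a grid. Replace each element t by two parallel copies with the price of t. The *high copy* comes first, immediately followed by the *low copy*. Both are processed when t arrives, and an independent set contains at most one of them. From now on M, M°, R, U_θ and N_g refer to the copies.

Let y_t = Pr[v_t is high] and q_t = Pr[(1−κ)p_t ≤ v_t < 2Lp_t]. We regard h and y as supported on high copies, and q as supported on low copies.

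A high value satisfies v_t ≤ (1+1/L)(v_t − p_t) and v_t − p_t ≥ Lp_t. With (3) and Lemma 1(b), this gives

h(Z) ≤ (1+2τ⁴)R(Z), y_t ≤ 1/L, Σ_t P_t y_t ≤ Φ/L.  (6)

Our fractional solutions live on the low copies. They form the polymatroid

𝒳 = {x : 0 ≤ x ≤ q, and x is in the matroid polytope of M°}.

For x ∈ 𝒳 and any set Z,

Σ_{e∈Z} P_e x_e ≤ R(Z).  (7)

A high value w has *level* k ∈ ℤ if L·2^k ≤ w < L·2^{k+1}. We only consider levels that occur in the input. For a high copy f, let h_{f,k} be the part of h_f that comes from values of level k. Note that

h_{f,k} > 0 implies 2^k > P_f.  (8)

Let V_k = {a : P_a ≥ 2^k}. A *family* W = (W_k) consists of one set of copies for each level. Put

‖W‖ = Σ_k 2^k |W_k| and W̄_k = cl(V_k ∪ W_k).

**Definition.** A low copy e is *k-linked* to a high copy f if e precedes f, neither lies in W̄_k, and f ∈ cl(W̄_k + e). The *opportunity cost* of e is

c_e(W) = min{ P_e , Σ_{(f,k): e is k-linked to f} h_{f,k} }.

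We need two matroid facts. In a list of elements, possibly with repetitions, call an entry *new* if the preceding entries do not span it.

**Lemma 4.** Inserting or deleting one entry of a list changes the status (new or not) of at most one other entry. That entry comes later in the list.

*Proof.* An insertion can only turn later entries from new to not new. The number of new entries equals the rank of the list, which does not decrease. Deletion is the reverse operation. ∎

For a set Z and a family W, let Ex(Z,W) be the set of copies a that are spanned in M by

Z ∪ {b : P_b > P_a} ∪ ⋃_{k: 2^k > P_a} W_k.

We call these copies *exposed*. Note that cl°Z ⊆ Ex(Z,W).

**Lemma 5.** If Z is independent in M°, then R(Ex(Z,W)) ≤ P(Z) + ‖W‖.

*Proof.* List Z, and then the layers in decreasing order of price. Let m_g be the number of new entries in the segment N_g. Since Z is independent in M°,

m_g = r(U_g∪Z) − r(U_{g⁺}∪Z) = r_g(N_g) − |Z∩N_g|.

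Now insert each W_k just before the first layer of price less than 2^k, if there is one. By Lemma 4, Σ_g g·m_g decreases by at most ‖W‖.

After the insertions, the entries before the segment N_g include U_{g⁺} and span Ex(Z,W)∩N_g. So now m_g ≤ r_g(N_g) − r_g(Ex(Z,W)∩N_g). Multiply by g and sum. ∎

The next lemma is the only place where we use that the benchmark is online.

**Lemma 6.** Assume (★) and fix a good grid. There is x\* ∈ 𝒳 with ⟨P, x\*⟩ ≥ Φ/2 such that every family W satisfies

⟨c(W), x\*⟩ ≤ 3L‖W‖ + τΦ.

*Proof.* Represent each t ∈ Q by its high copy if v_t is high, and by its low copy otherwise. Let Q° be an M°-basis of the low copies in Q whose values satisfy v_t ≥ (1−κ)p_t. Put x\*_e = Pr[e∈Q°], so that x\* ∈ 𝒳.

By (2), 𝔼P(Q) ≥ (1−ε)Φ/(1+κ). Passing from Q to Q° loses, in expected P-weight,

- at most Φ/L on high values, by (6);
- at most εΦ/κ on values below (1−κ)p_t, by (2);
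- at most 2εΦ/κ in taking a basis, by Lemma 2.

Hence ⟨P, x\*⟩ ≥ Φ/2.

Fix W. Let J_k be the set of members of Q∖V_k that are spanned by W̄_k together with the earlier members of Q. Since Q is independent,

|J_k| = |Q∖V_k| − r(Q | W̄_k) ≤ |W_k| + r(V_k) − |Q∩V_k|.

We have V_k = U_g for the least grid point g ≥ 2^k, and distinct levels give distinct g. Lemma 2 therefore yields

Λ := Σ_k 2^k 𝔼|J_k| ≤ ‖W‖ + 2εΦ/κ.

We bound the total cost c_e(W) of the low copies in Q. Members of J_k have P_e < 2^k. So the low copies in ⋃J_k contribute at most Λ in expectation.

For each pair (f,k), at most one member of Q∖J_k is k-linked to f. Indeed, two such members would be parallel in M/W̄_k, which would put the later one in J_k. So the remaining low copies contribute at most Σ_{f,k} h_{f,k}·1{ℒ_{f,k}}, where ℒ_{f,k} is the event that some member of Q is k-linked to f.

The event ℒ_{f,k} depends only on the values of earlier elements, so it is independent of v_f. The expectation of the last sum therefore equals

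𝔼 Σ_{f,k} v_f · 1{v_f is high of level k} · 1{ℒ_{f,k}}.

Terms with f ∉ Q contribute at most 2εΦ by (2), because v_f ≤ 2(v_f − p_f). A nonzero term with f ∈ Q has f ∈ J_k and v_f < 2L·2^k, so these terms contribute at most 2LΛ.

In total, ⟨c(W), x\*⟩ ≤ 2εΦ + 3LΛ ≤ 3L‖W‖ + τΦ. ∎

## 5. Rounding a fractional solution

**Proposition 7.** For every grid and every x ∈ 𝒳 there are a polynomial-time policy Π(x) and a random family W, which can be sampled in polynomial time, such that 𝔼‖W‖ ≤ 4γΦ/L and Π(x) earns at least

H + (τ³/512)·⟨P − 4𝔼c(W), x⟩ − O(τ⁴)Φ.

We first define an offline solution as a function of independent random labels, and then implement it online. The solution runs greedy on the high values together with a sparse sample of x. It then gives a few of the blocked high values a second chance.

### 5.1 Labels and the offline solution

Each copy independently receives a label. A copy that is not *present* is *blank*.

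- A low copy e is present with probability x_e/2. It then carries two independent bits. The first is 1 with probability 1/2, and the second is 1 with probability σ.
- A high copy f is present with value w with probability 2·Pr[v_f = w], for each high w. It is then *real* with probability 1/2. A real copy is *marked* with probability γ. A present high copy also carries an independent *coin* that shows heads with probability 1/6.

All low copies count as real. From the label vector ω, define:

- S₀: the present low copies.
- S₁: the coloops of S₀ in M°.
- S₂: the members of S₁ whose first bit is 1.
- S: the members of S₂ whose second bit is 1.
- F: the present high copies.
- Y_k: the marked copies whose value has level k.
- I: the greedy M°-basis of S∪F, taken in arrival order.
- A: the real members of I.
- X_k = Y_k∖I.

Form a list that starts with A and continues, for each level k in decreasing order, with V_k followed by X_k. Each segment is in arrival order. The *winners* are the entries of the segments X_k that are new in M. Put

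Sol(ω) = A ∪ {winners whose coin shows heads}.

All its members are new entries of the list, so Sol(ω) is independent in M.

Let ω^{−a} be ω with the label of a made blank. It is independent of the label of a, and every function φ ≥ 0 satisfies

𝔼φ(ω^{−a}) ≤ 𝔼φ(ω) / Pr[a is blank].  (9)

The denominator is at least 1/2 for low copies and at least 1 − 2/L for high copies.

Deleting a coloop does not change which other elements are coloops. Hence:

Relabelling a member of S₁ does not change whether any other copy lies in S₁, S₂ or S.  (10)

### 5.2 Online implementation

Call a ∈ Sol(ω) *stable* if Sol(ω) and Sol(ω^{−a}) agree on the copies that precede a. Let val_a be the value in the label of a if a is high, and P_a if a is low. Put

B = 𝔼 Σ_{a ∈ Sol(ω), a stable} val_a.

**Lemma 8.** A polynomial-time policy Π(x) earns at least B − O(τ⁴)Φ.

*Proof.* We generate *true labels* online as follows.

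- If v_t is high, its high copy is present and real, with value v_t. Otherwise, with probability y_t/(1−y_t) it is present but not real, with a freshly sampled high value.
- The low copy is present with probability x_t/2 if v_t is high. It is present with probability x_t(1−y_t)/(2q_t) if (1−κ)p_t ≤ v_t < 2Lp_t. Otherwise it is blank.
- Marks, bits and coins are drawn afresh.

Given the label of the high copy, the low copy is present with probability x_t/2. So the true labels have the product law of Section 5.1.

The policy stores a label vector ζ, which is initially an independent sample from this law. At copy a, let ω be ζ with the label of a replaced by its true label. Test whether Sol(ω) and Sol(ζ) agree on the copies preceding a.

- If they agree, set ζ ← ω, and accept a if a ∈ Sol(ω).
- Otherwise reject a and keep ζ.

Accepted copies always remain in Sol(ζ), so the policy is feasible.

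Suppose ζ has the product law before step a. The true label of a is independent of ζ, so the pair (ζ,ω) is exchangeable. The test is symmetric in this pair, so the updated ζ again has the product law. By induction, at every step ω has the product law, and ζ is ω with the label of a independently resampled.

Let a ∈ Sol(ω) be stable. If a is high, then ζ = ω^{−a} with conditional probability at least 1 − 2/L, and in that case a is accepted. If a is low, then (10) shows that Sol(ζ) is Sol(ω) or Sol(ω^{−a}), so a is always accepted.

An accepted copy earns at least (1−κ)val_a. So the policy earns at least (1−κ)(1−2/L)B. Finally, B ≤ H + Φ ≤ 3Φ. ∎

### 5.3 Stable copies

Let Ex(ω) = Ex(I, (X_k)). Let K be the set of high copies f with f ∈ cl°((S∪F)_{<f}). The event f ∈ K does not depend on the label of f, and it implies f ∈ Ex(ω^{−f}). Define

s = 𝔼P(S) and β = 𝔼h(K).

By (7), Σ_{e∈cl°S₀} P_e x_e ≤ P(S₀). Therefore

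𝔼P(S₁) ≥ Σ_e P_e (x_e/2)·Pr[e ∉ cl°S₀] ≥ ⟨P,x⟩/2 − 𝔼P(S₀)/2 = ⟨P,x⟩/4.

It follows that

σ⟨P,x⟩/8 ≤ s ≤ σΦ.  (11)

We have 𝔼P(F) ≤ 2Φ/L and 𝔼‖(Y_k)‖ ≤ γH/L. So Lemma 5 and (6) give

𝔼R(Ex(ω)) ≤ s + O(τ⁴)Φ and β ≤ s + O(τ⁴)Φ.  (12)

**Lemma 9.**

- (a) If a ∈ S∪F is real and a ∉ Ex(ω^{−a}), then a ∈ A and a is stable.
- (b) Condition on everything except the coins. Each a ∈ A is stable with probability at least 1/2. Each winner is in Sol(ω) and stable with probability at least 1/8.

*Proof.* By (10), blanking a member a of S∪F removes only a from S∪F.

(a) Here a is a coloop of S∪F in M°. So passing from ω^{−a} to ω adds a to I and to A, and leaves every X_k unchanged.

Consider f ∈ X_k. If 2^k ≤ P_a, then a ∈ V_k already precedes f in the list, and the status of f is unchanged. If 2^k > P_a, then the old list up to and including f does not span a, because a is not exposed. By the exchange property, adding a does not change the status of f. So the winners are the same.

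(b) Let a ∈ A. By Lemma 4, passing from ω^{−a} to ω removes at most one copy b from I, and b arrives after a. The list changes by at most three operations: a is inserted, b may be deleted from A, and b may be inserted into some X_k.

By Lemma 4 again, at most three copies that precede a in arrival order change their winner status. So a is stable unless one of their coins shows heads. This has probability at most 3/6.

Blanking a winner leaves I unchanged and deletes one list entry. At most one other copy changes its winner status. So the required probability is at least (1/6)(5/6) ≥ 1/8. ∎

We now add up the contributions to B. A real present high copy f lies in A exactly when f ∉ K. By Lemma 9, the high copies in A contribute at least

Σ_f h_f ( Pr[f∉K] − ½·Pr[f ∈ Ex(ω^{−f})∖K] ) = H − β/2 − ½ Σ_f h_f Pr[f ∈ Ex(ω^{−f})].

By (6), (9) and (12), this is at least H − β/2 − s/2 − O(τ⁴)Φ.

By Lemma 9(a), the low copies contribute at least

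s − Σ_e P_e (σx_e/4)·Pr[e ∈ Ex(ω^{−e})] ≥ s − (σ/2)·𝔼R(Ex(ω)) ≥ s − O(τ⁴)Φ.

The first step uses (7) and (9). The second uses (11) and (12).

Writing Win for the set of winners, we obtain

B ≥ H + (s − β)/2 + 𝔼val(Win)/8 − O(τ⁴)Φ.  (13)

### 5.4 The family W and the value of the winners

Define

C_k = {e ∈ S₂∖V_k : e ∈ cl(V_k ∪ Y_k ∪ (S₂−e))} and W_k = Y_k ∪ C_k.

**Lemma 10.** 𝔼‖W‖ ≤ 4γΦ/L.

*Proof.* Condition on S₁ and Y_k. Give the members of S₁ independent uniform times in [0,1], and let S₂ consist of those with time at most 1/2.

The set S₁∖V_k is independent in M/V_k. So at most |Y_k| of its members are spanned by V_k ∪ Y_k together with the members of smaller time.

Let π_e = Pr[e ∈ cl(V_k ∪ Y_k ∪ (S₂−e))]. This event is independent of the time of e. If it occurs and the time of e exceeds 1/2, then e is one of the members just counted. Hence Σ_{e∈S₁∖V_k} π_e/2 ≤ |Y_k|.

The left side equals 𝔼|C_k|. So 𝔼‖W‖ ≤ 2γH/L ≤ 4γΦ/L. ∎

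Let

β′ = Σ_{f,k} h_{f,k}·Pr[ f∈K and f ∈ cl(W̄_k ∪ S) ].

**Lemma 11.** 𝔼val(Win) ≥ (γ/8)(β − β′).

*Proof.* The set X_k is spanned by A ∪ V_k and the winners of level at least k. Summing a geometric series gives

val(Win) ≥ (L/2) Σ_k 2^k·r(X_k | A∪V_k).  (14)

Put J = I∩F. Condition on everything except which members of J are real or marked. This fixes I and X_k. The real members of J form a uniformly random subset J₁. Put J₂ = J∖J₁ and Z = V_k ∪ (I∩S).

Since I∖V_k is independent in M/V_k,

r(Z∪J₁) + r(Z∪J₂) = r(Z) + r(Z∪J).

By submodularity and monotonicity,

r(X_k∪Z∪J₁) + r(X_k∪Z∪J₂) ≥ r(X_k∪Z) + r(Z∪J).

Subtracting gives r(X_k | Z∪J₁) + r(X_k | Z∪J₂) ≥ r(X_k | Z). Now Z∪J₁ = A∪V_k, the sets J₁ and J₂ have the same law, and Z ⊆ S∪V_k. Hence

𝔼r(X_k | A∪V_k) ≥ ½·𝔼r(X_k | S∪V_k).

The last rank is at least the number of f ∈ Y_k such that f ∈ K and f ∉ cl(S ∪ V_k ∪ (Y_k−f)). This pair of conditions does not involve the label of f. It holds whenever f ∈ K and f ∉ cl(W̄_k∪S).

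Finally, L·2^k·Pr[f∈Y_k] ≥ γh_{f,k}/2. Substituting into (14) proves the lemma. ∎

### 5.5 What remains blocked is opportunity cost

**Lemma 12.** β′ ≤ (σ/2)·⟨𝔼c(W), x⟩ + O(τ⁴)Φ.

*Proof.* Condition on everything except the second bits. This fixes S₂, F and W. The set S contains each member of S₂ independently with probability σ.

By the definition of C_k, the set S₂∖W̄_k is independent in M/W̄_k. Consider the pairs (f,k) with h_{f,k} > 0 and f ∈ cl(W̄_k∪S₂). Only these pairs can contribute to β′. Each has a unique minimal set Γ = Γ(f,k) ⊆ S₂∖W̄_k with f ∈ cl(W̄_k∪Γ). Moreover, f ∈ cl(W̄_k∪S) if and only if Γ ⊆ S.

If Γ(f,k) ⊆ Z ⊆ S₂, then f ∈ Ex(Z,W) by (8). So Lemma 5 and (6) give

Σ_{(f,k): Γ(f,k) ⊆ Z} h_{f,k} ≤ P(Z) + Δ, where Δ = 2τ⁴Φ + 2‖W‖.  (15)

By Lemma 10, 𝔼Δ = O(τ⁴)Φ. We split the pairs into four cases.

1. **Γ is empty.** By (15) with Z = ∅, these pairs contribute at most 𝔼Δ to β′.

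2. **|Γ| ≥ 2.** Then Γ ⊆ S with probability at most σ². By (15) with Z = S₂, these pairs contribute at most σ²(Φ + 𝔼Δ) = O(τ⁴)Φ.

3. **Γ = {e}, and e arrives after f.** Under our conditioning, the event f ∈ K depends only on the second bits of copies before f. It is therefore independent of the event e ∈ S. These pairs contribute at most σβ, which is O(τ⁴)Φ by (11) and (12).

4. **Γ = {e}, and e precedes f.** Then e is k-linked to f. Let ℓ_e be the sum of h_{f,k} over the pairs of this kind for a given e. Applying (15) to Z = {e∈S₂ : ℓ_e > P_e} gives

   Σ_{e∈S₂} ℓ_e ≤ Σ_{e∈S₂} min{ℓ_e, P_e} + Δ ≤ Σ_{e∈S₂} c_e(W) + Δ.

   Each such pair has Γ ⊆ S with probability σ.

Together the four cases give

β′ ≤ σ·𝔼 Σ_{e∈S₂} c_e(W) + O(τ⁴)Φ.

It remains to remove the dependence between W and the event e ∈ S₂. Suppose e ∈ S₂ is k-linked to some copy. Then e ∉ V_k∪C_k, so e is a coloop of V_k ∪ Y_k ∪ S₂ in M. By (10), blanking e removes only e from S₂, so it leaves C_k and W_k unchanged. Thus every link of e survives, and c_e(W(ω)) ≤ c_e(W(ω^{−e})).

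The copy e is present with first bit 1 with probability x_e/4, independently of ω^{−e}. By (9),

𝔼[1{e∈S₂}·c_e(W)] ≤ (x_e/4)·𝔼c_e(W(ω^{−e})) ≤ (x_e/2)·𝔼c_e(W). ∎

**Proof of Proposition 7.** By (12), s − β ≥ −O(τ⁴)Φ. So in (13) we may lower the coefficient of s − β from 1/2 to γ/64, at a cost of O(τ⁴)Φ. With Lemma 11, the terms in β then cancel:

B ≥ H + (γ/64)(s − β′) − O(τ⁴)Φ.

By (11) and Lemma 12,

s − β′ ≥ (σ/8)·⟨P − 4𝔼c(W), x⟩ − O(τ⁴)Φ.

Since γσ = τ³, Lemmas 8 and 10 complete the proof. ∎

## 6. Proof of the theorem

The family W in Proposition 7 depends on x, and we cannot compute x\*. However, x\* has low cost for every cheap family, which is enough for no-regret learning.

Fix a grid, and put m = (n/τ)² and λ = nΦ/τ. For i = 1,…,m:

1. Let xⁱ maximize ⟨Σ_{j<i} uʲ, x⟩ − λ‖x‖₂² over x ∈ 𝒳.
2. Sample the family Wⁱ that Proposition 7 assigns to xⁱ.
3. Put uⁱ = P − 4c(Wⁱ), as a vector on the low copies.

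Step 1 maximizes a separable concave quadratic over a polymatroid. This takes polynomial time by the decomposition algorithm [8] and submodular minimization. The policy Π₂ runs Π(xⁱ) for a uniformly random i, with fresh randomness.

The standard regret bound for this follow-the-regularized-leader rule [13, Theorem 2.11] states that, for every sequence (uⁱ) and every x ∈ 𝒳,

Σ_i ⟨uⁱ, x − xⁱ⟩ ≤ λ‖x‖₂² + Σ_i ‖uⁱ‖₂² / (2λ).

Here ‖x‖₂² ≤ n and |uⁱ_e| ≤ 3P_e ≤ 3Φ. So the right side is at most 6τΦm.

Assume (★), take a good grid, and let x = x\*. By Lemma 6 and the bound 𝔼‖Wⁱ‖ ≤ 4γΦ/L, we have 𝔼⟨c(Wⁱ), x\*⟩ ≤ 13τΦ. Hence

(1/m) Σ_i 𝔼⟨uⁱ, xⁱ⟩ ≥ Φ/2 − 52τΦ − 6τΦ ≥ Φ/4.

Apply Proposition 7 conditionally on each xⁱ. It shows that Π₂ earns at least

H + τ³Φ/2048 − O(τ⁴)Φ.

If H ≥ (1−2τ⁴)Φ, this is at least (1+κ)Φ for small enough τ. Otherwise Π₁ earns at least (1+κ)Φ by Lemma 3.

Now consider at most 2n+1 candidate policies: Π₀, together with Π₁ and Π₂ for each grid that contains a price. All of them are feasible on every instance.

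- If (★) fails, Π₀ earns at least OPT/(2−ε).
- If (★) holds, some candidate earns at least (1+κ)Φ ≥ (1+κ)OPT/2.

In both cases the best candidate earns at least (1/2 + ε/4)·OPT.

We choose a candidate by simulation, before any value arrives. The value of a policy is

Σ_{t,w} w·Pr[v_t = w]·Pr[t is accepted | v_t = w].

By Hoeffding's inequality, polynomially many simulations estimate all these conditional probabilities, for all candidates, within ε/(32n), except with probability ε/16. There are no loops, so 𝔼v_t ≤ OPT for every t. Each candidate's value is therefore estimated within (ε/32)·OPT.

Running the candidate with the largest estimate earns at least

(1 − ε/16)(1/2 + ε/4 − ε/16)·OPT ≥ (1/2 + ε/8)·OPT. ∎
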